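\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\F}{\mathbb F_2}
\newcommand{\m}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dl}{dl}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Products of nilpotent groups and Lie algebras]
{Products of nilpotent groups and Lie algebras.\\ The case of an abelian factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Distributive laws of Hopf algebras link factorizations of Lie algebras to
factorizations of groups. We use this link to prove that
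\begin{itemize}
\item[-] a product of an abelian group and a nilpotent group of class two can
be perfect and non-trivial, and finite $2$-groups of this form have every
derived length
\item[-] in characteristic different from two, a Lie algebra of any dimension
which is the sum of an abelian subalgebra and a nilpotent subalgebra of class
$c$ is soluble, of derived length at most $(c+2)^3$.
\end{itemize}
Thus the Kegel--Wielandt theorem does not extend to infinite groups, and the
derived length of a finite product of two nilpotent groups is not bounded in
terms of their classes. We also obtain a skew brace with nilpotent
multiplicative group and non-soluble additive group.
\end{abstract}

\maketitle

\section*{Introduction}

It\^o \cite{Ito} proved that a group $G=AB$ with abelian subgroups $A$ and $B$
is metabelian. By the theorem of Wielandt \cite{Wielandt} and Kegel
\cite{Kegel}, a finite group $G=AB$ with nilpotent subgroups $A$ and $B$ is
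soluble. The search for a common generalization has led to two long-standing
questions; see the monograph \cite{AFG} and \cite[Problem 14.43]{Kourovka}.
\begin{itemize}
\item[(Q1)] Is every product of two nilpotent groups soluble?
\item[(Q2)] Is the derived length of a finite product of two nilpotent groups
bounded by a function of their classes?
\end{itemize}
For finite groups, Pennington \cite{Pennington} showed that the term of the
derived series indexed by the sum of the two classes is nilpotent. Cossey and
Stonehewer \cite{CS} showed that it need not be trivial. For finite $p$-groups
there are bounds involving the orders of the commutator subgroups of $A$ and
$B$, see \cite{Mann}. To our knowledge, both questions have remained open even
when $A$ is abelian and $B$ has class two. Smoktunowicz and Vendramin asked a
related question, see \cite{SV} and \cite[Problem 19.90]{Kourovka}.
\begin{itemize}
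\item[(Q3)] If the multiplicative group of a skew brace is nilpotent, is its
additive group soluble?
\end{itemize}
The answer is positive for finite skew braces \cite{TQ} and for two-sided ones
\cite{Nasybullov}.

There is a parallel theory for Lie algebras. A \emph{finite-dimensional} sum of
two nilpotent subalgebras is soluble in characteristic zero \cite{Goto} and in
odd characteristic \cite{Panyukov,Zusmanovich}. The case of an abelian summand
had been treated earlier by Kostrikin \cite{Kostrikin} and Petravchuk
\cite{Petravchuk}, and Petravchuk found a counterexample in characteristic two.
In arbitrary dimension It\^o's argument still applies. Beyond it we know only
of partial results, notably Petravchuk's work on the sum of an abelian
subalgebra and a subalgebra of class two.

Our aim is to settle (Q1)--(Q3), and the Lie algebra problem with an abelian
summand. We prove the following.
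\begin{itemize}
\item[-] All three questions have negative answers. For (Q1) and (Q2) one
factor can be taken abelian and the other of class two, which is best possible
by It\^o's theorem (Theorem \ref{thm:groups} and Corollary \ref{cor:brace}).
\item[-] Whenever $2$ is invertible, the sum of an abelian Lie algebra and a
nilpotent one is soluble, with derived length bounded in terms of the class
alone (Theorem \ref{thm:Lie}).
\end{itemize}

We take the viewpoint of distributive laws from B\"ohm's treatment of crossed modules of monoids
\cite{Bohm}. There the invertibility of a multiplication morphism
$q\colon YB\to A$ is turned into a distributive law $BY\to YB$. This is done in
a general monoidal category, so that Hopf algebras and groups are instances of
one construction. We do not assume the split epimorphism of \cite{Bohm}, only the
invertibility of $q$. In Section \ref{sec:Hopf} we move this datum from
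coalgebras to sets along a monoidal functor. Nilpotency classes do not grow in
the process and non-solubility survives, so a Lie algebra of Petravchuk's type
becomes a counterexample to (Q1). The functor itself is classical \cite{DG},
and so is the use of square-zero parameters to turn Lie brackets into group
commutators. In Section \ref{sec:two} we give an elementary model by $3\times3$
matrices, which provides the finite and the perfect examples. In Section
\ref{sec:odd} we study the distributive law on the centre of the nilpotent
summand, and prove the theorem on Lie algebras.

Two problems are left open. We do not decide (Q2) for groups of odd order,
apart from the case in Corollary \ref{cor:torsionfree}. Nor do we treat sums of
two non-abelian nilpotent Lie algebras in characteristic different from two.

\section{Factorized Hopf algebras versus factorized groups}\label{sec:Hopf}

A factorization $G=AB$ of a group is \emph{exact} if $A\cap B=1$. For a group
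or a Lie algebra $X$, the terms of the derived series are $X^{(0)}=X$,
$X^{(1)}$, \dots, and $\dl X$ is the derived length.

In this section $k$ is a field, unadorned tensor products are over $k$, and $R$
is a commutative $k$-algebra. For a coalgebra $C$ put
\[
\Gamma_R(C):=\{g\in C\otimes R \mid \Delta(g)=g\otimes_R g,\ \varepsilon(g)=1\}.
\]
This is a functor from coalgebras to sets. For a Hopf algebra $H$, the set
$\Gamma_R(H)$ is a group under the multiplication of $H\otimes R$.

\begin{proposition}\label{prop:transfer}
The following assertions hold.
\begin{itemize}
\item[(1)] For coalgebras $C$ and $D$, the map $(g,h)\mapsto g\otimes_R h$ is a
bijection $\Gamma_R(C)\times\Gamma_R(D)\to\Gamma_R(C\otimes D)$.
\item[(2)] Let $Y$ and $B$ be Hopf subalgebras of a Hopf algebra $H$ for which
the multiplication $q\colon Y\otimes B\to H$ is invertible. Then
$\Gamma_R(H)=\Gamma_R(Y)\,\Gamma_R(B)$ is an exact factorization.
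\end{itemize}
\end{proposition}

\begin{proof}
(1) The inverse sends $f$ to
$((1\otimes\varepsilon)f,(\varepsilon\otimes1)f)$. Indeed, applying
$1\otimes\varepsilon\otimes\varepsilon\otimes1$ to $\Delta(f)=f\otimes_R f$
shows that $f$ is the tensor product of these two elements.

(2) The map $q$ is an isomorphism of coalgebras, so $\Gamma_R(q)$ is bijective.
By part (1), it is the multiplication
$\Gamma_R(Y)\times\Gamma_R(B)\to\Gamma_R(H)$.
\end{proof}

In the situation of part (2), the multiplication $B\otimes Y\to H$ followed by
$q^{-1}$ is a distributive law $B\otimes Y\to Y\otimes B$ in the category of
coalgebras, as in the proof of \cite[Theorem 1.1]{Bohm}. Its image under
$\Gamma_R$ is the rule which rewrites a product $by$ in the form $y'b'$.

We apply this to universal enveloping algebras. For the relation between their
factorizations and those of Lie algebras see also \cite[Section 2]{AN}.

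\begin{theorem}\label{thm:transfer}
Consider a Lie algebra $L$ over $k$ which is the direct sum, as a vector space,
of subalgebras $A$ and $B$. Put $R:=k[t_1,t_2,\dots]/(t_1^2,t_2^2,\dots)$, and
write $G_X:=\Gamma_R(U(X))$ for any Lie algebra $X$. The following assertions
hold.
\begin{itemize}
\item[(1)] $G_L=G_AG_B$ is an exact factorization.
\item[(2)] If $X$ is nilpotent of class at most $c$, then so is $G_X$.
\item[(3)] If $L^{(d)}\neq0$, then $G_L^{(d)}\neq1$.
\end{itemize}
\end{theorem}

\begin{proof}
(1) The multiplication $U(A)\otimes U(B)\to U(L)$ is invertible by the
Poincar\'e--Birkhoff--Witt theorem, so Proposition \ref{prop:transfer} applies.

(2) We use induction on $c$, the case $c=0$ being trivial. Extend a basis of
the centre $Z$ of $X$ to an ordered basis of $X$ in which it comes first. The
coproduct of an ordered monomial is the sum over its pairs of complementary
submonomials. Hence the ordered monomials define a coalgebra isomorphism
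$U(X)\cong U(Z)\otimes U(X/Z)$. Under it, the projection to $U(X/Z)$ becomes
$\varepsilon\otimes1$. By Proposition \ref{prop:transfer}~(1), the kernel of
$G_X\to G_{X/Z}$ is $G_Z$. This is central in $G_X$, because $U(Z)$ is central
in $U(X)$. Since $G_{X/Z}$ has class at most $c-1$, the claim follows.

(3) If $l\in L$ and $r\in R$ with $r^2=0$, then $1+rl$ belongs to $G_L$ and has
inverse $1-rl$. For $r^2=s^2=0$ we have
\begin{equation}\label{eq:comm}
(1-rl)(1-sl')(1+rl)(1+sl')=1+rs\,[l,l'].
\end{equation}
Define brackets by $\delta_0(l)=l$ and $\delta_{i+1}=[\delta_i,\delta_i]$, with
disjoint variables in the two arguments. The values of $\delta_d$ span
$L^{(d)}$, so some $l:=\delta_d(l_1,\dots,l_{2^d})$ is non-zero. By
\eqref{eq:comm}, the corresponding group commutator of the elements $1+t_il_i$
is $1+t_1\cdots t_{2^d}\,l\neq1$.
\end{proof}

\begin{example}\label{ex:Lie}
Let $k$ have characteristic two. The following is a matrix form of a
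counterexample of the kind found by Petravchuk \cite{Petravchuk}; we claim no
originality for the Lie algebra.

The symmetric $3\times3$ matrices of trace zero form a five-dimensional Lie
algebra $L$. For $\{i,j,n\}=\{1,2,3\}$ put $S_n:=E_{ij}+E_{ji}$, where the
$E_{ij}$ are the matrix units. Then $S_n^2=E_{ii}+E_{jj}$ and
\begin{equation}\label{eq:S}
[S_i,S_j]=S_n.
\end{equation}
So $S_1,S_2,S_3$ span a perfect subalgebra, and $L$ is not soluble.

The diagonal matrices in $L$ form an abelian subalgebra $A$. The three matrices
$b_n:=S_n+S_n^2$ span a complement $B$ of $A$. With the standard basis vectors
$e_i$ and $w_n:=e_i+e_j$, we have $b_n=w_nw_n^T$. Since $w_i^Tw_j=1$ and
$w_n=w_i+w_j$,
\[
[b_i,b_j]=w_iw_j^T+w_jw_i^T=b_1+b_2+b_3 .
\]
The bracket of $b_1+b_2+b_3$ with any $b_i$ is therefore $2(b_1+b_2+b_3)=0$.
Thus $B$ is a nilpotent subalgebra of class two.

By Theorem \ref{thm:transfer}, the group $G_L$ is not soluble, although it is
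the product of an abelian subgroup and a subgroup of class at most two. This
answers (Q1).
\end{example}

\section{Nilpotency classes versus derived length in characteristic two}
\label{sec:two}

We now realize Example \ref{ex:Lie} by orthogonal matrices. The proofs in this
section do not depend on Section \ref{sec:Hopf}.

Let $R$ be a commutative $\F$-algebra and let $\m$ be an ideal such that
\begin{equation}\label{eq:square}
r^2=0\qquad\text{for all } r\in\m.
\end{equation}
Squaring is additive in $R$, so it suffices to check \eqref{eq:square} on
generators of $\m$. Every $\lambda\in1+\m$ satisfies $\lambda^2=1$. Writing
$\one:=(1,1,1)^T$, consider the groups
\begin{align*}
G(\m)&:=\{g\in M_3(R)\mid g^Tg=1,\ \det g=1,\ g\equiv1\bmod\m\},\\
A(\m)&:=\{g\in G(\m)\mid g\text{ is diagonal}\},\\
B(\m)&:=\{g\in G(\m)\mid g\one=\one\}.
\end{align*}

\begin{proposition}\label{prop:factor}
The following assertions hold.
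\begin{itemize}
\item[(1)] $G(\m)=A(\m)B(\m)$ is an exact factorization.
\item[(2)] $A(\m)$ is an elementary abelian $2$-group of cardinality $|\m|^2$.
\item[(3)] $B(\m)$ is nilpotent of class at most two and has cardinality
$|\m|^3$.
\item[(4)] $G(\m)$ is locally finite, and $g^8=1$ for all $g\in G(\m)$.
\end{itemize}
\end{proposition}

\begin{proof}
Since $\one^T\one=1$, the module $R^3$ is the orthogonal direct sum of $R\one$
and $W:=\one^\perp$. The vectors $e_1+e_2$ and $e_2+e_3$ form a basis of $W$,
and in this basis the bilinear form on $W$ is the determinant. Hence
restriction to $W$ identifies the orthogonal matrices fixing $\one$ with
$SL_2(R)$. In particular they all have determinant $1$. The change of basis is
defined over $\F$, so
\begin{equation}\label{eq:B}
B(\m)\cong\{\beta\in SL_2(R)\mid\beta\equiv1\bmod\m\}.
\end{equation}

(1) Take $g\in G(\m)$ and write $g\one=(\lambda_1,\lambda_2,\lambda_3)^T$. Each
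$\lambda_i$ lies in $1+\m$, so $a:=\diag(\lambda_1,\lambda_2,\lambda_3)$ is
orthogonal. The matrix $b:=a^{-1}g$ is orthogonal, is congruent to $1$ and
fixes $\one$. Thus $\det b=1$, and then $\det a=1$ too. So $g=ab$ with
$a\in A(\m)$ and $b\in B(\m)$. A diagonal matrix fixing $\one$ is the identity.

(2) The elements of $A(\m)$ are the matrices $\diag(\lambda,\mu,\lambda\mu)$
with $\lambda,\mu\in1+\m$.

(3) For $r,s\in\m$ put
$u(s):=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$ and
$v(r):=\left(\begin{smallmatrix}1&0\\r&1\end{smallmatrix}\right)$.
A matrix $\beta$ as in \eqref{eq:B} has an invertible upper left entry. So it
can be written uniquely as $v(r)\diag(\lambda,\lambda^{-1})u(s)$ with
$r,s\in\m$ and $\lambda\in1+\m$. This gives the cardinality. The middle factor
is a scalar matrix, because $\lambda^{-1}=\lambda$. Moreover, by
\eqref{eq:square},
\[
u(s)v(r)=\begin{pmatrix}1+rs&s\\r&1\end{pmatrix}
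=(1+rs)\begin{pmatrix}1&s\\r&1+rs\end{pmatrix}=(1+rs)\,v(r)u(s).
\]
Hence the group \eqref{eq:B} is abelian modulo its central subgroup of scalar
matrices.

(4) Finitely many elements of $\m$ generate a finite subring of $R$, which
proves local finiteness. For $g\in G(\m)$, the matrix $N:=g+1$ has entries in
$\m$. By the Cayley--Hamilton theorem $N^3=c_1N^2+c_2N+c_3$ with $c_i\in\m$.
Squaring gives $N^6=0$. Therefore $g^8=1+N^8=1$.
\end{proof}

For $r\in\m$ and $n\in\{1,2,3\}$ put $x_n(r):=1+rS_n$, with $S_n$ as in Example
\ref{ex:Lie}. This is a symmetric matrix whose square is $1$ and whose
determinant is $1+r^2=1$. So it belongs to $G(\m)$. By \eqref{eq:comm} and
\eqref{eq:S}, for $\{i,j,n\}=\{1,2,3\}$ and $r,s\in\m$ we have
\begin{equation}\label{eq:root}
[x_i(r),x_j(s)]=x_n(rs).
\end{equation}

\begin{lemma}\label{lem:derived}
The following assertions hold.
\begin{itemize}
\item[(1)] $G(\m)^{(d)}=1$ if and only if $\m^{2^d}=0$.
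\item[(2)] If every element of $\m$ is a product of two elements of $\m$, then
$G(\m)$ is perfect.
\end{itemize}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:root} and induction on $d$, the group $G(\m)^{(d)}$ contains
$x_n(r_1\cdots r_{2^d})$ for every $n$ and all $r_i\in\m$. So it is non-trivial
if $\m^{2^d}\neq0$. On the other hand, if $g$ and $h$ are congruent to $1$
modulo an ideal $I$, then $[g,h]-1=g^{-1}h^{-1}(gh-hg)$ has entries in $I^2$.
So the elements of $G(\m)^{(d)}$ are congruent to $1$ modulo $\m^{2^d}$.

(2) By \eqref{eq:root}, every $x_n(r)$ is a commutator. By \eqref{eq:square},
\[
x_n(r)\,x_n(s)\,x_n(r+s)=1+rs\,S_n^2 .
\]
So $G(\m)^{(1)}$ contains $1+tS_n^2$ for all $t\in\m$, and these matrices
generate $A(\m)$.

Now take any $g\in G(\m)$. Its diagonal entries are invertible and its other
entries lie in $\m$. Multiplying it on the left by suitable matrices $x_3(r)$,
$x_2(r')$ and $x_1(r'')$, in this order, we clear the entries in positions
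$(2,1)$, $(3,1)$ and $(3,2)$. The resulting matrix is upper triangular and
orthogonal, so it lies in $A(\m)$. Thus $g\in G(\m)^{(1)}$.
\end{proof}

\begin{theorem}\label{thm:groups}
Each of the following is realized by a group with an exact factorization $AB$,
where $A$ is an elementary abelian $2$-group and $B$ is nilpotent of class at
most two.
\begin{itemize}
\item[(1)] For any $n\geq1$, a finite group of order $2^{5(2^n-1)}$ and derived
length $\lfloor\log_2n\rfloor+1$.
\item[(2)] A non-trivial, perfect, countable, locally finite group of exponent
dividing $8$.
\end{itemize}
\end{theorem}

\begin{proof}
(1) Take $R:=\F[t_1,\dots,t_n]/(t_1^2,\dots,t_n^2)$ and $\m:=(t_1,\dots,t_n)$.
Then $|\m|=2^{2^n-1}$, and $\m^j=0$ if and only if $j>n$. Apply Proposition
\ref{prop:factor} and Lemma \ref{lem:derived}~(1).

(2) By Proposition \ref{prop:factor} and Lemma \ref{lem:derived}~(2), it
suffices to find a countable ring with a non-zero ideal $\m$ which satisfies
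\eqref{eq:square} and in which every element is a product of two elements.

Suppose that $R$ is finite, that $\m$ satisfies \eqref{eq:square}, and that
$r\in\m$. Put
\[
R':=R[y,z]/(y^2,\,z^2,\,yz+r).
\]
This ring is finite. The ideal $\m'$ generated by $\m$, $y$ and $z$ satisfies
\eqref{eq:square}, and $r=yz$ in $R'$. We claim that $R\to R'$ is injective.
The ring $R[y,z]/(y^2,z^2)$ is free over $R$ with basis $1,y,z,yz$, and in it
\[
(\alpha+\beta y+\gamma z+\delta yz)(yz+r)
=\alpha r+\beta r\,y+\gamma r\,z+(\alpha+\delta r)\,yz .
\]
If this element lies in $R$, then $\alpha=\delta r$, and the element equals
$\alpha r=\delta r^2=0$. This proves the claim.

Carrying out this step for all elements of $\m$ in turn, we embed $(R,\m)$ in a
finite pair of the same kind in which each element of $\m$ is such a product.
Start with $\F[t]/(t^2)$ and the ideal $(t)$, iterate, and take the union.
\end{proof}

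Part (1) answers (Q2), and part (2) strengthens the answer to (Q1).

Recall that a \emph{skew brace} is a set with two group structures, the
\emph{additive} one $(g,h)\mapsto gh$ and the \emph{multiplicative} one
$(g,h)\mapsto g\circ h$, such that
$g\circ(hh')=(g\circ h)\,g^{-1}\,(g\circ h')$.

\begin{corollary}\label{cor:brace}
There are skew braces whose multiplicative group is nilpotent of class at most
two, and whose additive group is
\begin{itemize}
\item[(1)] a finite $2$-group of any prescribed derived length, or
\item[(2)] non-trivial and perfect.
\end{itemize}
\end{corollary}

\begin{proof}
We use the skew brace of an exact factorization $G=AB$ from \cite{SV}. For
$g=ab$ put $g\circ h:=ahb$. Then $(ab)\circ(a'b')=(aa')(b'b)$, so
$(G,\circ)\cong A\times B^{\mathrm{op}}$. The skew brace axiom is the equality
$ahh'b=(ahb)(b^{-1}a^{-1})(ah'b)$. Apply this to the groups of Theorem
\ref{thm:groups}.
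\end{proof}

\begin{remark}
Corollary \ref{cor:brace} answers (Q3). Here too class two is best possible,
since a skew brace with abelian multiplicative group has metabelian additive
group \cite{Nasybullov,TQ}.
\end{remark}

\section{Factorized Lie algebras versus soluble Lie algebras}\label{sec:odd}

In this section Lie algebras are over a commutative ring, and no finiteness
condition is imposed. Throughout, $L=A+B$, where $A$ is an \emph{abelian}
subalgebra and $B$ is a subalgebra. The sum need not be direct.

We write $x\cdot l:=[x,l]$, and read iterated products from right to left. For
submodules $X$ and $Y$, we denote by $X^n\cdot Y$ the span of the elements
$x_1\cdot x_2\cdots x_n\cdot y$ with $x_i\in X$ and $y\in Y$. Thus $B$ has
class at most $c$ if and only if $B^c\cdot B=0$. The centralizer of $X$ in $L$
is denoted by $C_L(X)$.

Let $U_X$ be the unital algebra of operators on $L$ generated by the operators
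$x\cdot(-)$ for $x\in X$. Interchanging two adjacent factors in a product of
such operators changes it by a shorter product. By induction on the length,
\begin{equation}\label{eq:reorder}
U_L=U_AU_B=U_BU_A .
\end{equation}
This is the form in which we use the distributive law. In particular, the ideal
generated by a submodule $X$ is $U_AU_BX=U_BU_AX$.

\subsection{Subalgebras containing $B$}

\begin{lemma}\label{lem:over}
The following assertions hold.
\begin{itemize}
\item[(1)] Any submodule $P$ with $B\subseteq P$ and $B\cdot P\subseteq P$ is a
subalgebra, and $P=B+I$ for some ideal $I$ of $L$.
\item[(2)] If $\dl B\leq\delta$ and $B^n\cdot L\subseteq B$ for some $n\geq1$,
then $\dl L\leq n(\delta+1)$.
\item[(3)] If $Z$ is a submodule of the centre of $B$ and $J$ is the ideal of
$L$ generated by $Z$, then $C_L(Z)\subseteq B+C_L(J)$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Put $A':=A\cap P$. Then $P=B+A'$ and $[A',A']=0$, so
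\begin{equation}\label{eq:PP}
[P,P]\subseteq B\cdot P\subseteq P.
\end{equation}
The ideal generated by $A'$ is $I=U_BU_AA'=U_BA'$, and it lies in $P$.

(2) Apply part (1) to $P:=B+B^{n-1}\cdot L$. Since $B\cdot P\subseteq B$, we
get $[P,P]\subseteq B$ from \eqref{eq:PP}. Hence $\dl P\leq\delta+1$. If $n=1$,
then $P=L$ and we are done. If $n>1$, then $L/I$ satisfies the hypothesis with
$n-1$ in place of $n$, and $\dl I\leq\delta+1$. The claim follows by induction.

(3) Since $C_L(Z)$ contains $B$, it equals $B+K$ with $K:=A\cap C_L(Z)$. The
elements of $K$ commute with $A$ and with $Z$. So they commute with
$J=U_AU_BZ=U_AZ$.
\end{proof}

\subsection{The action of the centre of $B$}

The next proposition is the only place where the invertibility of $2$ is used.

\begin{proposition}\label{prop:key}
Assume that $2$ is invertible in the base ring. Let $Z$ be the centre of $B$
and put $V:=Z^2\cdot L$. Then $[V,V]$ is contained in the largest ideal $N$ of
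$L$ that lies in $B$.
\end{proposition}

\begin{proof}
The argument uses only that $Z$ is a central submodule of $B$. Passing to
$L/N$, we may therefore assume that $B$ contains no non-zero ideal of $L$, and
we have to show that $[V,V]=0$.

For $a\in A$ and $z\in Z$, choose $a^z\in A$ with $z\cdot a-a^z\in B$. We claim
that
\begin{equation}\label{eq:hol}
a^z\cdot l\equiv z\cdot a\cdot l \pmod B\qquad\text{for all }l\in L.
\end{equation}
For $l\in A$ both sides are zero. For $l\in B$ we have $z\cdot l=0$, so
$z\cdot a\cdot l=[z\cdot a,l]\equiv[a^z,l]$. This proves \eqref{eq:hol}.

Take $a_1,a_2\in A$ and $y,z\in Z$, and put
\[
e:=a_1^z\cdot a_2\cdot y-a_2^z\cdot a_1\cdot y .
\]
The algebra $U_A$ is commutative. So for any $u\in U_A$, by \eqref{eq:hol},
\[
u(e)=a_1^z\cdot a_2\cdot u(y)-a_2^z\cdot a_1\cdot u(y)
\equiv z\cdot a_1\cdot a_2\cdot u(y)-z\cdot a_2\cdot a_1\cdot u(y)=0
\pmod B.
\]
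Hence the ideal $U_BU_Ae$ generated by $e$ lies in $B$, and so $e=0$.

Applying the derivations $z\cdot(-)$ and $y\cdot(-)$ to $[a_1,a_2]=0$, we obtain
\begin{equation}\label{eq:Leibniz}
[y\cdot z\cdot a_1,\,a_2]+[a_1,\,y\cdot z\cdot a_2]
+[y\cdot a_1,\,z\cdot a_2]+[z\cdot a_1,\,y\cdot a_2]=0 .
\end{equation}
Since $y\cdot B=0$, we have $y\cdot z\cdot a_i=y\cdot a_i^z=-a_i^z\cdot y$. So
the first two terms of \eqref{eq:Leibniz} add up to
\[
a_2\cdot a_1^z\cdot y-a_1\cdot a_2^z\cdot y=e=0 .
\]
The last two terms depend only on the classes of $a_1$ and $a_2$ modulo $B$.
As $L=A+B$, it follows that
\begin{equation}\label{eq:anti}
[y\cdot l,\,z\cdot l']=-[z\cdot l,\,y\cdot l']
\qquad\text{for all } l,l'\in L \text{ and } y,z\in Z.
\end{equation}

Now fix $l,l'\in L$, and put $T(w,y,z):=[w\cdot y\cdot l,\,z\cdot l']$ for
$w,y,z\in Z$. This is symmetric in its first two arguments because $Z$ is
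abelian. It changes sign when the last two are interchanged, by \eqref{eq:anti}
applied to $w\cdot l$ and $l'$. Therefore
\begin{align*}
T(w,y,z)&=-T(w,z,y)=-T(z,w,y)=T(z,y,w)\\
&=T(y,z,w)=-T(y,w,z)=-T(w,y,z).
\end{align*}
Since $2$ is invertible, $T=0$. Thus $[V,Z\cdot L]=0$, and in particular
$[V,V]=0$.
\end{proof}

\subsection{The bound on the derived length}

\begin{theorem}\label{thm:Lie}
Consider a Lie algebra $L$ over a commutative ring in which $2$ is invertible.
If $L=A+B$, where $A$ is an abelian subalgebra and $B$ is a nilpotent
subalgebra of class at most $c$, then $L$ is soluble and $\dl L\leq(c+2)^3$.
\end{theorem}

\begin{proof}
We use induction on $c$. For $c=0$ the algebra $L$ is abelian, so let $c\geq1$.
Let $Z$ be the centre of $B$ and let $J$ be the ideal of $L$ generated by $Z$.
The image of $B$ in $L/J$ has class at most $c-1$, so $\dl(L/J)\leq(c+1)^3$.
Since $(c+2)^3-(c+1)^3=3c^2+9c+7$, it suffices to prove that
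\begin{equation}\label{eq:J}
\dl J\leq2c^2+4c+3 .
\end{equation}
We do this by passing to three successive quotients of $L$. The images of $A$,
$B$, $Z$ and $J$ in them are denoted by the same letters. We use repeatedly
that $\dl B\leq c$, and that the operators of $Z$ commute with those of $B$.

Let $V$ and $N$ be as in Proposition \ref{prop:key}. Then $B\cdot V\subseteq V$,
so Lemma \ref{lem:over}~(1) applies to $P:=B+V$. Write $P=B+I$ with an ideal
$I$ of $L$. By Proposition \ref{prop:key}, $V+N$ is an ideal of $P$ whose
derived algebra lies in $N\subseteq B$. The quotient $P/(V+N)$ is an image of
$B$. Hence
\[
\dl I\leq\dl P\leq c+1+c=2c+1 .
\]

In $L_1:=L/I$ we have $Z^2\cdot L_1\subseteq B$, and so
\[
Z^2\cdot B^c\cdot L_1=B^c\cdot Z^2\cdot L_1\subseteq B^c\cdot B=0 .
\]
By Lemma \ref{lem:over}~(3), it follows that
$Z\cdot B^c\cdot L_1\subseteq B+C_{L_1}(J)$.

The centralizer of an ideal is an ideal, so we may form $L_2:=L_1/C_{L_1}(J)$.
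There $Z\cdot B^c\cdot L_2\subseteq B$, and so $Z\cdot B^{2c}\cdot L_2=0$. By
Lemma \ref{lem:over}~(3) again, $B^{2c}\cdot L_2\subseteq B+C_{L_2}(J)$.

In $L_3:=L_2/C_{L_2}(J)$ we thus have $B^{2c}\cdot L_3\subseteq B$. Lemma
\ref{lem:over}~(2) gives $\dl L_3\leq2c(c+1)$.

An ideal meets its centralizer in an abelian ideal. So the image of $J$ in
$L_2$ has derived length at most $2c(c+1)+1$, and its image in $L_1$ has
derived length at most $2c(c+1)+2$. Adding $\dl I\leq2c+1$ yields \eqref{eq:J}.
\end{proof}

Together with Example \ref{ex:Lie}, this gives the following.

\begin{corollary}\label{cor:iff}
For a field $k$ the following assertions are equivalent.
\begin{itemize}
\item[(i)] Every Lie algebra over $k$ which is the sum of an abelian subalgebra
and a nilpotent subalgebra is soluble.
\item[(ii)] The characteristic of $k$ is not two.
\end{itemize}
\end{corollary}

Finally, we return to groups. We use the correspondences of Mal'cev and Lazard
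in the following form, see \cite[Chapters 9 and 10]{Khukhro}. Let $G$ be a
torsion-free nilpotent group, or a finite $p$-group of class less than $p$.
Then there is a nilpotent Lie algebra $L$, over $\mathbb Q$ or over
$\mathbb Z_{(p)}$ respectively, with the following properties.
\begin{itemize}
\item[-] $G$ is a subgroup of $L$ for the Baker--Campbell--Hausdorff product,
and $G$ spans $L$.
\item[-] The span of any subgroup of $G$ is a subalgebra with the same class
and the same derived length.
\item[-] An $n$-fold group commutator is congruent to the corresponding Lie
bracket modulo the term $\gamma_{n+1}(L)$ of the lower central series.
\end{itemize}

\begin{corollary}\label{cor:torsionfree}
Let $G$ be a torsion-free nilpotent group, or a finite $p$-group of class less
than $p$ for an odd prime $p$. If $G=AB$, where $A$ is abelian and $B$ has
class at most $c$, then $\dl G\leq(c+2)^3$.
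\end{corollary}

\begin{proof}
Let $\mathfrak a$ and $\mathfrak b$ be the spans of $A$ and $B$ in $L$. By
Theorem \ref{thm:Lie} it suffices to show that $L=\mathfrak a+\mathfrak b$.
Modulo $\gamma_{n+1}(L)$, the module $\gamma_n(L)$ is spanned by elements
$g\in G\cap\gamma_n(L)$. Write such an element as a group product $g=ab$ with
$a\in A$ and $b\in B$. Since $g$ is central modulo $\gamma_{n+1}(L)$, the
Baker--Campbell--Hausdorff formula gives $b=a^{-1}g\equiv-a+g$. Hence
$\gamma_n(L)\subseteq\mathfrak a+\mathfrak b+\gamma_{n+1}(L)$ for all $n\geq1$.
The claim follows since $L$ is nilpotent.
\end{proof}

\begin{remark}
The bound in Corollary \ref{cor:torsionfree} does not depend on the class of
$G$. By Theorem \ref{thm:groups}~(1), no such bound exists for all finite
nilpotent groups, already for $c=2$.
\end{remark}

\end{document}
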